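# Non-Hyperoctahedral Linear Categories of Two-Colored Partitions: All Possible Intertwiners

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mang and Weber determined the possible parameter values of non-hyperoctahedral categories of two-colored partitions. These categories describe only the quantum groups whose intertwiners are spanned by partitions. We drop that hypothesis in all three non-hyperoctahedral cases. Apart from finitely many dimensions, every intertwiner space is spanned by the products of blocks and determinants which it contains. In cases $\mathcal O$ and $\mathcal S$, partitions alone suffice up to a sharp degree bound.

## 1. Introduction

Let $S_N\subseteq G\subseteq U_N^+$ be a compact matrix quantum group with fundamental representation $u$. By [Wo88] it is determined by the spaces $\operatorname{Fix}(w)$ of fixed vectors of the words $w$ in $u$ and $\bar u$. These spaces consist of linear combinations of partition vectors $T_p$ and form a *linear category*. The partitions $p$ for which $T_p$ itself is an intertwiner form a category $\mathcal C_G$. If they span the linear category, $G$ is called *easy* ([BS09], [TW18]).

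Mang and Weber assign to a category $\mathcal C$ a tuple $Z(\mathcal C)$ of six sets of integers. The last one, $X(\mathcal C)$, collects the color distances between legs of crossing blocks. The main theorem of [MW20] places $Z(\mathcal C)$ in an explicit table $\mathsf Q$ whenever $\mathcal C$ is non-hyperoctahedral, that is, of case $\mathcal O$, $\mathcal B$ or $\mathcal S$.

For a general $G$ this constrains only $\mathcal C_G$. A linear combination can be an intertwiner although none of its terms is, even on three or four points [GW19]. The three cases, however, make sense without easiness. We say that $G$ is of

- **case $\mathcal O$** if $O_N\subseteq G$;
- **case $\mathcal B$** if $G$ contains the bistochastic group $B_N\cong O_{N-1}$ and $\mathcal C_G$ contains the two singletons $\uparrow_\circ\otimes\uparrow_\bullet$;
- **case $\mathcal S$** if $\mathcal C_G$ contains $\uparrow_\circ\otimes\uparrow_\bullet$ and the four-block colored $\circ\bullet\circ\bullet$.

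An *elementary tensor* is a product of blocks and determinants on disjoint sets of legs (Definition 2.2).

**Main Theorem** [Theorem 8.3]. *There is an absolute constant $N_0$ with the following property. Let $G$ be of case $\mathcal O$ with $N\ge3$, $N\ne4$, or of case $\mathcal B$ with $N\ge4$, $N\neq5$, or of case $\mathcal S$ with $N\ge N_0$. Then every space $\operatorname{Fix}(w)$ is spanned by the elementary tensors it contains.*

*In case $\mathcal S$ this also holds for every $N\ge5$ if the projective version $PG$ is $S_N$ or $S_N^+$.*

**Corollary** [Corollary 8.4]. *Let $G$ be as above, of case $\mathcal O$ or $\mathcal S$. Put $b=2N$ or $b=2N-2$, respectively.*

*(a) $\mathcal C_G$ spans all intertwiners with fewer than $b$ legs.*

*(b) If $G$ is defined by relations with fewer than $b$ legs, or if $0\notin X(\mathcal C_G)$, then the whole linear category is spanned by a category of partitions with parameters in $\mathsf Q$.*

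Both values of $b$ are optimal, and the Main Theorem fails in the excluded dimensions $4$ (case $\mathcal O$) and $5$ (case $\mathcal B$); see Section 8.3. We do not compute $N_0$, and we do not list which systems of determinant relations occur. The proviso on $PG$ is automatic for $N=5$ [Ba18]. For $6\le N<N_0$ it would follow from the maximality conjecture for $S_N\subset S_N^+$, which we do not settle in that range.

Steps 1 and 2 determine the quantum group generated by a single factor $u\bar u$. This concerns the maximality questions of [BBCC11] and [Mc26], and we prove what is needed. We use lowest weight vectors in the sense of Jones [Jo01] and a conjugation operator familiar from [VV07].

Steps 3 and 4 show that different copies of this quantum group, called walls, interact only by commuting or through one-dimensional representations. The model is Green's normal form for graph products ([Gr90], [CF17]). Related rigidity results for two small fusion categories are in [IMP13] and [Li15].

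## 2. Reminder on Definitions

**Notation 2.1.** Throughout, $\mathcal A$ is the Hopf $*$-algebra of a compact quantum group of Kac type. Its Haar state $h$ is a faithful trace.

Representations are unitary and finite-dimensional. We write $\pi\pi'$ for tensor products, $\bar\pi=(\pi_{ij}^*)$, and $d_\pi$ for the dimension. A *constituent* is an irreducible subrepresentation, and a *character* is a one-dimensional representation. Conjugation reverses products, so each statement has a mirror version. The algebras generated by the coefficients of $\pi\bar\pi$ and of $\bar\pi\pi$ are $\mathsf L(\pi)$ and $\mathsf R(\pi)$.

Matrices carry the Hilbert–Schmidt norm, and $E$ is the orthogonal projection onto the intertwiners. Then
$$\|E(T)\|^2=h\big(\operatorname{Tr}(T^*\pi T\pi^*)\big).\tag{2.1}$$
The map $E$ commutes with rotations, with left and right partial traces, and with $T\mapsto1\otimes T\otimes1$.

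We fix a Hopf $*$-surjection $\mathcal A\to\mathcal O(H)$, called restriction. In the *orthogonal setting* $H=O_n$ with $n\ge3$, $n\ne4$. In the *symmetric setting* $H=S_N$ with $N\ge5$.

**Definition 2.2.** An *elementary tensor* arises by partitioning the legs and placing a block or a determinant on each part $I$.

(a) In the orthogonal setting a block is $\sum_ie_i\otimes e_i$. A determinant is $\sum_{g\in S_n}\operatorname{sgn}(g)\,e_{g(1)}\otimes\dots\otimes e_{g(n)}$.

(b) In the symmetric setting a block is $\sum_ie_i^{\otimes I}$. A determinant is $\sum_{g\in S_N}\operatorname{sgn}(g)\bigotimes_{j\in I}e_{g(\kappa(j))}$, where $\kappa\colon I\to\{1,\dots,N\}$ misses at most one value.

Case $\mathcal O$ uses (a) with $n=N$, and case $\mathcal S$ uses (b). Case $\mathcal B$ uses singletons $\mathbf 1=\sum_ie_i$ together with the tensors (a) of $\mathbf 1^\perp\cong\mathbb C^{N-1}$.

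## 3. Tools: Walls and Transport

**Definition 3.1.** A *wall* is a Hopf $*$-subalgebra $W\subseteq\mathcal A$ which is isomorphic, compatibly with restriction, to $\mathcal O(K)$. Here $K\in\{PO_n,PU_n,PU_n^+\}$ in the orthogonal setting and $K\in\{S_N,S_N^+\}$ in the symmetric one. The wall is *free* if $K$ is $PU_n^+$ or $S_N^+$.

We write $\mathfrak a\in W$ for an irreducible representation with coefficients in $W$, and call it *big* if $d_{\mathfrak a}>1$. The algebra $M_n$, respectively $\mathbb C^N$, on which $K$ acts is $A_W$.

We use the following facts. For free walls they follow from the $SO(3)$ fusion rules ([Ba97], [Ba99]).

**(W1)** A wall has at most one non-trivial character $\varepsilon$. It exists only for $K=S_N$ and for $K=PO_n$ with $n$ even. Its kernel $K_0$ is a non-abelian simple group.

**(W2)** A big representation has dimension at least $3$, and its tensor powers contain every irreducible of the wall. Hence distinct walls share no big representation. Likewise, the powers of a non-trivial representation of $K_0$ contain every irreducible of $K_0$.

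**(W3)** If $W$ is free or $K=S_N$, then $A_W=1\oplus\mathfrak v$ with $\mathfrak v$ irreducible and $\dim\operatorname{Hom}(\mathfrak v\mathfrak v,\mathfrak v)=1$. So the Q-system structure on $1\oplus\mathfrak v$ is unique up to unitary isomorphism.

**(W4)** The algebra $M_n$ has no non-trivial $SO_n$-equivariant automorphism, and $\mathbb C^N$ has no non-trivial $S_N$-equivariant one.

**Definition 3.2.** In the orthogonal setting, a *letter* is a representation on $\mathbb C^n$ restricting to $g\mapsto g$ or to $g\mapsto g\det g$. In the symmetric setting, it is a product $u_0\gamma$ of the magic unitary $u_0$ of a wall and a character $\gamma$.

By (W3) and (W4) the wall determines $u_0$. Letters are closed under conjugation and under multiplication by characters on either side.

**Lemma 3.3.** *Let the wall $U$ commute elementwise with $\mathsf L(\pi)$, and put $\theta(a)=d_\pi^{-1}\sum_{k,l}\pi_{kl}^*a\pi_{kl}$. Then*
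$$a\pi_{ij}=\pi_{ij}\theta(a)\qquad(a\in U).$$
*The map $\theta$ is an isomorphism onto a wall $U^\pi$ commuting with $\mathsf R(\pi)$, and the corresponding map for $\bar\pi$ is its inverse. If $\mathsf L(\pi)$ and $\mathsf R(\pi)$ are walls, then $U=\mathsf L(\pi)$ if and only if $U^\pi=\mathsf R(\pi)$.*

*Proof.* Commuting $a$ past $\pi_{ij}\pi_{kl}^*$ gives the formula. Together with unitarity of $\pi$ and $\bar\pi$, it shows that $\theta$ is an injective Hopf $*$-homomorphism with the stated inverse, and that its image commutes with all $\pi_{kl}^*\pi_{ij}$. Since $\mathcal O(H)$ is commutative, $\theta$ preserves restriction. If $U=\mathsf L(\pi)$, then $U^\pi\subseteq\mathsf R(\pi)$, and (W2) gives equality. The converse is the mirror statement. ∎

We call $U^\pi$ the *transport* of $U$. We write $U\perp W$ if $U$ and $W$ are distinct commuting walls.

## 4. Step 1: One Letter in the Orthogonal Setting

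**Proposition 4.1.** *For every letter $u$, the algebras $\mathsf L(u)$ and $\mathsf R(u)$ are walls with the same $K$.*

Let $w_m$ be either of the two alternating words of length $m$ in $u,\bar u$. Then $\operatorname{End}(w_m)$ lies between the Temperley–Lieb algebra $TL_m$ and the image of the Brauer algebra. Let $f_m$ be the Jones–Wenzl projection, $\rho_m$ its range, and $d_m$ its rank, so that $d_{m+1}=nd_m-d_{m-1}$.

If $\operatorname{End}(w_m)=TL_m$ for all $m$, both algebras are free walls. Otherwise let $k\ge2$ be the least exception. Let $M\ne0$ be the orthogonal complement of the non-crossing pairings in $\operatorname{Fix}(w_{2k})$. By minimality:

- $\rho_m$ is irreducible for $m<k$, and $\rho_k$ is disjoint from its complement in $w_k$;
- every contraction of two cyclically adjacent legs kills $M$.

Consequently $\operatorname{End}(\rho_k)=\mathbb Cf_k\oplus M$, and $\rho_{k-1}$ embeds into $\rho_{k+1}$. Write $s_{ij}$ for the flip of legs $i,j$.

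### 4.1. Short Relations

**Lemma 4.2.** *If $k\le3$, then $s_{13}\in\operatorname{End}(w_3)$.*

*Proof.* If $k=2$, the crossing is an intertwiner, and hence so is every pairing.

Let $k=3$. The pairings of $\mathbb Z_6$ are linearly independent. The crossing ones are:

- the three diameters, which form $s_{13}$;
- $A_j=\{j,j+3\}\{j-1,j+1\}\{j+2,j+4\}$ for $j\in\mathbb Z_3$;
- $B_i$, consisting of $\{i,i+1\}$ and a crossing, for $i\in\mathbb Z_6$.

Write $x\in M$ as $\mu s_{13}+\sum a_jA_j+\sum b_iB_i$ modulo $TL_3$. The coefficient of the crossing after contracting $i,i+1$ is
$$nb_i+b_{i-1}+b_{i+1}+a_i+a_{i+1}=0 .$$
This determines $b$ from $a$, with
$$b_0=b_3=\frac1{n-1}\Big(a_2-\frac n{n+2}(a_1+a_2+a_3)\Big).$$
Suppose $s_{13}$ is not an intertwiner. Then $x\mapsto a$ is injective on $M$.

Under $O_n$, the space $\rho_3$ consists of the traceless tensors and one irreducible copy of $\mathbb C^n$. On traceless tensors $x$ acts, up to an additive scalar, as
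$$\mu s_{13}+a_1c+a_3c^{-1}+b_0(s_{12}+s_{23}),$$
where $c$ is a $3$-cycle. No non-zero subrepresentation of $\rho_3$ consists only of symmetric or only of antisymmetric tensors, because the partial trace of its projection is a multiple of $f_2$.

Choose $x$ to be an eigenvector of the rotation by two legs.

**Case 1:** The eigenvalue is not $1$. Then $\mu=0$, and we may take $a=(\omega,1,\bar\omega)$ with $\omega$ a primitive third root of unity. So $b_0=1/(n-1)$. The eigenvalues on symmetric and antisymmetric tensors are $-1\pm2b_0$. Those on tensors of mixed symmetry are $\frac12\pm\sqrt{9/4+b_0^2}$. These four numbers are distinct, and $\mathbb C^n$ shares at most one of them. Thus some eigenspace is purely symmetric or purely antisymmetric, a contradiction.

**Case 2:** The rotation is trivial on $M$. Then $\dim M=1$, and we may take $a=(1,1,1)$, so that $b_0=-2/(n+2)$. The eigenvalues on traceless tensors are $2\pm p$ and $-1\pm p'$, where $p=\mu+2b_0$ and $p'=\mu-b_0$. They can take only two values. This forces one of $p,p'$ to vanish and the other to be $0$ or $\pm3$. But $0<|p-p'|<3$. ∎

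### 4.2. Long Relations

Assume $k\ge4$, and put $q=n^2-2$. Then $d_2=q+1$, $d_3=nq$ and $d_4=q^2+q-1$.

Choose an orthogonal basis $(X^a)$ of $i\mathfrak{so}_n$, with elements of equal norm and $\sum(X^a)^2=1$. Put $\Omega_{ij}=\sum_aX_i^aX_j^a$. The Casimir operator on $w_m$ is $C=m+2\sum_{i<j}\Omega_{ij}$. Let $\phi(\alpha)$ be its normalized trace on a subrepresentation $\alpha$.

Since $\phi$ is additive on tensor products, the recursion for $\rho_m$ gives, with $n=2\cosh\vartheta$,
$$\phi_m:=\phi(\rho_m)=\coth\vartheta\,\big((m+1)\coth((m+1)\vartheta)-\coth\vartheta\big).$$
This is convex in $m$. As $\phi_2=2+2/(q+1)$ and $\phi_3=3+4/q$, we get
$$\phi_{m+1}-\phi_m>1+2/q=n^2/q\qquad(m\ge2).\tag{4.1}$$

**Lemma 4.3.** *Let $d$ be the least dimension of a constituent of either version of $\rho_4$. Then*
$$d_{k-1}<(2nd_{k-4}+d_{k-3})\Big(\frac4{q+1}+\frac{(q-2)^2}{d}\Big).\tag{4.2}$$

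*Proof.* Let $\nu$ be the larger of the two values of $\|E(\Omega_{14})\|^2$ on $w_4$.

**Part 1: Monotonicity.** Put $\Phi_\pi(\xi)=\sum\pi_{ij}\xi\pi_{ij}^*$ on $L^2(\mathcal A,h)$. Then $\Phi_{\pi\pi'}=\Phi_\pi\Phi_{\pi'}$ and $\Phi_\pi^*=\Phi_{\bar\pi}$. The operator norm of $\Phi_\pi$ is at most $d_\pi$, since $\Phi_\pi/d_\pi$ is unital, completely positive and trace-preserving.

Let $\Omega$ couple the outer letters of $u\pi v$. By (2.1) and traciality,
$$\|E(\Omega)\|^2=\sum_{a,b}\langle\xi_{ab},\Phi_\pi\eta_{ab}\rangle,\qquad \xi_{ab}=\operatorname{Tr}(u^*X^auX^b),\quad\eta_{ab}=\operatorname{Tr}(X^avX^bv^*).$$
For $v=\bar u$ we have $\eta=\xi$. Hence $\sum\|\Phi_u\xi_{ab}\|^2\le\nu$, and likewise $\sum\|\Phi_{\bar v}\eta_{ab}\|^2\le\nu$ for $v\in\{u,\bar u\}$. Cauchy–Schwarz gives, for every representation $\beta$,
$$\|E(\Omega)\|^2\le d_\beta\,\nu\quad\text{on }u\bar u\,\beta\,\bar vv.\tag{4.3}$$
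The same holds with $u$ and $\bar u$ exchanged.

**Part 2: A lower bound for $\nu$.** Let $P$ project onto a copy of $\rho_{k-1}$ in $\rho_{k+1}$, and put $P^0=P-(d_{k-1}/d_{k+1})f_{k+1}$. Then $P^0\perp TL_{k+1}$, $\|P^0\|^2\le d_{k-1}$, and
$$|\operatorname{Tr}(P^0C)|=d_{k-1}(\phi_{k+1}-\phi_{k-1}).$$
If $j-i+1<k$, then $E(\Omega_{ij})\in TL_{k+1}$. So only $\Omega_{1k}$, $\Omega_{2,k+1}$ and $\Omega_{1,k+1}$ contribute to this trace.

Multiply each of these $\Omega_{ij}$ by the Jones–Wenzl projection on the legs $i+2,\dots,j-2$, and apply $E$. This does not change its trace against $P^0$. The three resulting operators are orthogonal, as partial traces over the first or last leg show. By (4.3) their squared norms are at most $nd_{k-4}\nu$, $nd_{k-4}\nu$ and $d_{k-3}\nu$. Cauchy–Schwarz and (4.1) yield
$$d_{k-1}\,n^4/q^2<(2nd_{k-4}+d_{k-3})\,\nu .$$

**Part 3: An upper bound for $\nu$.** Rotation by two legs turns $\Omega_{14}$ into $\pm Q$, where
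$$Q=\sum_a\zeta_a\zeta_a^*,\qquad\zeta_a=\sum_je_j\otimes X^a\otimes e_j,\qquad \operatorname{Tr}Q=n^2 .$$
The vector $(1-f_4)\zeta_a$ lies in the span of the three vectors obtained by inserting a cup into $X^a$. In units of $\|X^a\|^2$, their Gram matrix is tridiagonal with entries $1,n,1$, and their inner products with $\zeta_a$ are $-1,0,-1$. Hence $\|(1-f_4)\zeta_a\|^2=(2/q)\|\zeta_a\|^2$.

So $Q$ has trace $2n^2/q$ on the copies of $\rho_2$, and the remaining trace $\kappa:=n^2(q-2)/q$ on $\rho_4$. For a positive $T$ supported on constituents of dimension at least $e$, one has $\|E(T)\|^2\le(\operatorname{Tr}T)^2/e$. Therefore
$$\nu\le\frac{(2n^2/q)^2}{q+1}+\frac{\kappa^2}d .$$
Together with Part 2 this is (4.2). ∎

**Lemma 4.4.** *The assumption $k\ge4$ is contradictory.*

*Proof.* **Case 1:** $k\ge5$. Then $d=d_4$, so the last factor in (4.2) is at most $3/2$. Moreover $nd_{k-4}\le\frac65d_{k-3}$, and
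$$d_{k-1}=(q+1)d_{k-3}-nd_{k-4}\ge\tfrac{34}5d_{k-3}.$$
Thus (4.2) gives $\frac{34}5<\frac{17}5\cdot\frac32$, which is false.

**Case 2:** $k=4$. Now (4.2) reads
$$d<\frac{3(q-2)^2(q+1)}{(q+4)(q-3)}.$$
Put $t=1-q/d$. Then $t<1/2$ if $q=7$, and $t<2/3$ if $q\ge14$. Let $\alpha\subseteq\rho_4$ have dimension $d$ and projection $P$.

Let $y$ be the component of $\Omega_{14}$ in $M$. Part 3 above gives $\|y\|^2\le\kappa^2(1/d-1/d_4)$. Since $y\perp f_4$,
$$\tfrac12|\phi(\alpha)-\phi_4|=|\operatorname{Tr}(Py)|/d\le\kappa(1/d-1/d_4).$$
As $\rho_3$ is irreducible, $\operatorname{Tr}_1P=(d/d_3)f_3$. Using (4.1), $\kappa\le q$ and $\kappa/d_4\ge1/(q+2)$, we obtain
$$z:=\frac1d\sum_a\operatorname{Tr}\Big(PX_1^a\sum_jX_j^a\Big)=\frac{\phi(\alpha)-\phi_3+1}2\ \ge\ t+\frac2{q+1}.$$

The map $T\mapsto\operatorname{Tr}_{234}(P(T\otimes1)P)$ on $M_n$ is equivariant, hence scalar on traceless matrices. Its eigenvalue on $1$ is $d/n$, and its trace is $\|\operatorname{Tr}_1P\|^2=d^2/d_3$. It follows that
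$$\frac1d\sum_a\|PX_1^aP\|^2=\frac{t}{(1-t)(q+1)} .$$
In particular $t\ge0$. By Cauchy–Schwarz,
$$(q+1)(1-t)z^2\le t\,\phi(\alpha)=t\,(2z+2+4/q).$$
The function $z^2/(2z+2+4/q)$ increases for $z>0$. So we may substitute $z=t+2/(q+1)$, which gives
$$t^2\big((q+1)(1-t)-6\big)+t\Big(2-\frac8{q+1}-\frac4q\Big)+\frac4{q+1}\le0 .$$
For $q=7$ the left side is at least $\frac12-2t^2>0$. For $q\ge14$ it exceeds $t-t^2\ge0$. ∎

*Proof of Proposition 4.1.* Outside the free case, Lemmas 4.2 and 4.4 show that $s_{13}$ is an intertwiner of both words $w_3$. So $\mathsf L(u)$ and $\mathsf R(u)$ are commutative. There is no closed group strictly between $PO_n$ and $PU_n$ [BBCC11, Section 2]. Both groups are therefore $PO_n$ if $k=2$ and $PU_n$ if $k=3$. ∎

## 5. Step 2: One Letter in the Symmetric Setting

**Proposition 5.1.** *For all sufficiently large $N$, a quantum group $S_N\subseteq K\subseteq S_N^+$ is $S_N$ or $S_N^+$.*

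In this section $u$ is the magic unitary of $K\neq S_N^+$. Let $\rho_m\subseteq u^{\otimes m}$ consist of the functions of $m$ indices which vanish when two adjacent indices agree and sum to zero in each index. These are the irreducibles of $S_N^+$. Write $f_m$ and $d_m$ for their projections and dimensions.

Let $k$ be least such that the complement $M$ of the non-crossing partitions in $\operatorname{Fix}(u^{\otimes k})$ is non-zero. Then $\rho_m$ is irreducible for $2m<k$. Each $x\in M$ vanishes when two cyclically adjacent indices agree, and sums to zero in each index.

By $S_N$-invariance, the value of $x$ depends only on the partition $p$ formed by equal indices. If $p$ has $|p|\le N$ blocks and a singleton, then
$$(N-|p|+1)\,x(p)=-\sum x(p'),\tag{5.1}$$
where $p'$ runs over the ways of merging that singleton into another block.

Clearly $k\ge4$. If $k=4$, the crossing is an intertwiner and $K=S_N$. Every partition of $\mathbb Z_5$ has a singleton or joins two neighbors, so (5.1) excludes $k=5$. This case is due to Freslon and Speicher; see [Mc26], which also studies $k=6$.

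**Lemma 5.2.** *For large $N$ we have $k\ne6$.*

*Proof.* Suppose $k=6$, so that $\operatorname{End}(\rho_3)=\mathbb Cf_3\oplus M$. Write $[\lambda]$ for the $S_N$-module $(N-|\lambda|,\lambda)$. Then
$$\rho_3=T\oplus[2]\oplus[11]\oplus[1],\qquad T=[3]\oplus2[21]\oplus[111],$$
where $T$ consists of the functions supported on distinct triples.

The projection onto a constituent $\alpha$ lies in $\theta f_3+M$, with $\theta=d_\alpha/d_3$. So it agrees with $\theta f_3$ on all matrix entries whose two first indices coincide. Comparing ranks on such a diagonal block gives $d_\alpha\ge d_3/N$.

The vector $\delta=e_1\otimes e_2\otimes e_1$ has squared norm $\frac12+O(1/N)$ in each of the isotypic components $[2]$ and $[11]$. Its squared distance from $\rho_3$ is $O(1/N)$. To see this, subtract from $e_1$ and $e_2$ the averages of two disjoint sets of about $N/2$ other basis vectors. Comparing diagonal entries at $\delta$ gives $\theta=j/2+O(1/N)$, where $\alpha$ contains $j$ of the modules $[2],[11]$.

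If $j=0$, then $\alpha=[1]$, which contradicts $d_\alpha\ge d_3/N$. Hence there are exactly two constituents, both with $\theta=\frac12+O(1/N)$. Thus $M=\mathbb Cx$, where $x$ has eigenvalues $\pm1+O(1/N)$ on $\rho_3$, of opposite signs on $[2]$ and $[11]$. It follows that
$$f:=x(135|246)=\langle e_2\otimes e_1\otimes e_2,x\delta\rangle=\pm1+O(1/N).$$
As $f\ne0$, the vector $x$ is rotation invariant.

On $T$ the operator $x$ is a combination of permutations of the legs. Because index sums vanish, the coefficient of $\sigma$ is $\sum_{J\subseteq\{1,2,3\}}(-1)^{3-|J|}x(\sigma|_J)$. Here $\sigma|_J$ keeps the strings of $\sigma$ starting in $J$ and has singletons elsewhere. By rotation invariance,
$$x|_T=\lambda+\mu s_{13}+\beta(s_{12}+s_{23})+\gamma(c+c^{-1}).$$
With $a=x(14|26|35)$, the formula and (5.1) give $\gamma=a+O(1/N)$ and
$$\beta=-x(13|24|5|6)+2x(13|2|4|5|6)-x(1|2|3|4|5|6)=O(1/N).$$

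The eigenvalues $\lambda+2\gamma\pm(\mu+2\beta)$ each occupy about one sixth of $\rho_3$. The eigenvalues $\lambda-\gamma\pm(\mu-\beta)$ each occupy about one third. Since both eigenspaces of $x$ occupy about one half, each pair consists of the two eigenvalues of $x$. As $\beta$ is small, this forces $\gamma=\beta=0$.

Hence $a=O(1/N)$. Repeated use of (5.1) now shows that the last two terms of $\beta$ are $O(N^{-3})$, while
$$x(13|24|5|6)=\frac f{(N-2)(N-3)}.$$
So $\beta\ne0$, a contradiction. ∎

**Lemma 5.3.** *For large $N$ we have $k<7$.*

*Proof.* All estimates below are uniform in $j$ and $m$. Let $\tau$ be a transposition, and put $\Phi(\xi)=\sum_{i,j}u_{ij}\xi u_{\tau i,\tau j}$ on $L^2(K)$. For fixed $i$ the summands are mutually orthogonal projections, so $0\le\Phi\le N$. Hence the functional $\Lambda(g)=\langle g(\Phi)1,1\rangle$ is non-negative on polynomials which are non-negative on $[0,N]$.

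Define monic polynomials $P_j$ by
$$P_j\big((z+z^{-1})^2\big)=\frac{z^{2j+1}-z^{-2j-1}}{z-z^{-1}} .$$
Then $\rho_j=P_j(u)$ in the fusion ring. The $P_j$ are orthonormal for the measure $\mu$ on $[0,4]$ whose moments are the Catalan numbers $C_j$, and $|P_j|\le2j+1$ there.

Let $\varphi(\alpha)$ be the normalized trace of $\tau$ on $\alpha$, and put $\varphi_j=\varphi(\rho_j)=P_j(N-2)/P_j(N)$. By (2.1), $\Lambda(x^j)=\|E(\tau^{\otimes j})\|^2$. Summing over constituents with multiplicity, we get
$$\Lambda(P_j)=d_j\varphi_j^2+\Delta_j,\qquad\Delta_j=\sum_{\alpha\subseteq\rho_j}d_\alpha(\varphi(\alpha)-\varphi_j)^2 .$$
Note that $\Delta_j=0$ for $2j<k$.

Define $\Lambda_0$ by $\Lambda_0(P_j)=d_j\varphi_j^2$. Write $N=(Q+Q^{-1})^2$ and $N-2=(R+R^{-1})^2$ with $Q,R>1$, and put $Y=R^2/Q$. Apply the identity
$$\frac{(R^l-R^{-l})^2}{Q^l-Q^{-l}}=Y^l-Y^{-l}+\frac{((Q/R)^l-(R/Q)^l)^2}{Q^l-Q^{-l}}$$
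with $l=2j+1$. It gives $\Lambda_0(P_j)=\omega P_j(x_0)+\epsilon_j$ for a constant $\omega$, where
$$x_0=(Y+Y^{-1})^2=N-4+O(1/N),\qquad \epsilon_0=4N^{-3}+O(N^{-4}),\qquad\sum_{j\ge1}(2j+1)|\epsilon_j|=O(N^{-4}).$$
So $\Lambda_0$ is an atom at $x_0$ plus a measure of density $4N^{-3}+O(N^{-4})$ with respect to $\mu$.

For $j\ge3$ let $g_j=(N-x)(x-x_0)^2x^{j-3}$. Then $\Lambda(g_j)\ge0$ and $\Lambda_0(g_j)=(4+o(1))C_{j-3}$. Moreover $g_j=-P_j+c_jP_{j-1}+\cdots$, with $c_j=N+2x_0-2j+1\le3N$. We also have
$$d_j\varphi_j^2\ge(N-7)^j,\qquad\varphi_{j+1}/\varphi_j=1-2/N+O(N^{-2}),\qquad C_{j+1}\le4C_j .$$

**Case 1:** $k=2m+1$ with $m\ge3$. A non-zero $x\in M$ embeds $\rho_m$ into $\rho_{m+1}$. Testing with $g_{m+1}$ gives
$$(4+o(1))N^{-2}(N-7)^m\le\Delta_{m+1}\le(4+o(1))C_{m-2},$$
which is false for large $N$.

**Case 2:** $k=2m$ with $m\ge4$. Now $\rho_{m-1}$ embeds into $\rho_{m+1}$. Testing with $g_m$ gives $\Delta_m\le(4+o(1))C_{m-3}$. Testing with $g_{m+1}$ then gives
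$$(16+o(1))N^{-2}(N-7)^{m-1}\le\Delta_{m+1}\le(12+o(1))NC_{m-3}.$$
This is false for $m=4$, because $C_1=1$, and therefore for all larger $m$. ∎

This proves Proposition 5.1. We let $N_0\ge5$ be its threshold.

## 6. Step 3: Relations between Two Walls

**Definition 6.1.** A *syllable* is an irreducible $\alpha$ with $d_\alpha\ge3$ such that $\mathsf L(\alpha)$ and $\mathsf R(\alpha)$ are walls. In the symmetric setting we also require $\alpha$ to be a big representation of a wall times a character.

For irreducible $\pi$, let $\mathsf D(\pi)$ be the set of walls having a big representation in $\pi\bar\pi$. We write $U\pi$ for the set of constituents of all $\mathfrak a\pi$ with $\mathfrak a\in U$, and define $\pi U$ likewise.

A character $\gamma$ occurs in $\pi\bar\pi$ at most once. Also $\mathsf D(\pi\gamma)=\mathsf D(\pi)$ and $\mathsf D(\gamma\pi)=\gamma\mathsf D(\pi)\gamma^{-1}$.

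**Lemma 6.2.** *Let $\pi,\pi'$ be irreducible.*

*(a) If $\alpha$ is a syllable and $\mathsf R(\alpha)\notin\mathsf D(\pi)$, then every constituent $\sigma$ of $\alpha\pi$ satisfies $\mathsf L(\alpha)\in\mathsf D(\sigma)$ and $d_\sigma\ge d_\alpha d_\pi/2$.*

*(b) If $U\notin\mathsf D(\pi)\cup\mathsf D(\pi')$ and $\pi'\subseteq\mathfrak a\pi$ with $\mathfrak a\in U$, then $\mathfrak a$ is a character.*

*Proof.* (a) By (W1), $\operatorname{End}(\alpha\pi)\cong\operatorname{Hom}(\bar\alpha\alpha,\pi\bar\pi)$ has dimension at most $2$. If $\alpha\pi$ is irreducible, then $\alpha\bar\alpha\subseteq\sigma\bar\sigma$.

Otherwise there are traceless self-adjoint unitaries $J',J$ with $J'\alpha J'=\alpha\varepsilon$ and $J\pi J=\varepsilon\pi$. The constituents are the two eigenspaces of $J'\otimes J$. The commutant of $J'$ is a subrepresentation of $\alpha\bar\alpha$ of dimension $d_\alpha^2/2>2$, so it has a big constituent. The map $T\mapsto(T\otimes1)|_\sigma$ embeds it into $\sigma\bar\sigma$.

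(b) This follows from (a). ∎

**Lemma 6.3.** *Let $\pi,\pi'$ be irreducible, with $U\notin\mathsf D(\pi)\cup\mathsf D(\pi')$ and $U'\notin\mathsf D(\bar\pi)\cup\mathsf D(\bar\pi')$. Suppose $\operatorname{Hom}(\mathfrak a\pi,\pi'\mathfrak b)\ne0$, where $\mathfrak a\in U$ and $\mathfrak b\in U'$ are not both characters. Then both are big, and $U\pi=\pi U'$.*

*Proof.* Let $\sigma$ be a common constituent. By Lemma 6.2(a) and its mirror version, both $\mathfrak a$ and $\mathfrak b$ are big, and $\sigma\subseteq\sigma\mathfrak b'$ for a big $\mathfrak b'\in U'$. Then $\operatorname{Hom}(\bar{\mathfrak a}\mathfrak a\pi,\pi\mathfrak b')\ne0$. So we may assume $\pi'=\pi$. By symmetry it suffices to show $U\pi\subseteq\pi U'$.

**Case 1:** $\pi\bar\pi$ contains no non-trivial character of $U$. Then $\mathfrak a\pi$ is irreducible and embeds into $\pi\mathfrak b$. Hence $\mathfrak a^{j}\pi\subseteq\pi\mathfrak b^{j}$ for all $j$, and (W2) applies.

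**Case 2:** $J\pi J=\varepsilon\pi$ for a self-adjoint unitary $J$. Write $U=\mathcal O(K)$. Every $K_0$-intertwiner $t\colon\mathfrak x\to\mathfrak y$ between representations of $K$ splits as $t_0+t_1$, with $t_i\in\operatorname{Hom}(\mathfrak x,\mathfrak y\varepsilon^i)$. Put
$$\Psi(t)=t_0\otimes1+t_1\otimes J.$$
This is a $*$-functor, and by Frobenius reciprocity it is bijective onto $\operatorname{Hom}(\mathfrak x\pi,\mathfrak y\pi)$. It identifies $U\pi$ with the irreducibles of $K_0$.

The involution $y\mapsto(J\otimes1)y(1\otimes J)$ preserves $\operatorname{Hom}(\mathfrak a\pi,\pi\mathfrak b)$. Choose an eigenvector $y$, and write $y^*y=\Psi(t)$. Composing $j$ copies of $y$ gives $y_j\colon\mathfrak a^j\pi\to\pi\mathfrak b^j$. Since $y$ commutes with $J$ up to sign, induction shows
$$y_{2j}^*y_{2j}=\Psi\big((t'\otimes t)^{\otimes j}\big),\qquad t'=t_0\pm t_1 .$$
The supports of $t$ and $t'$ are non-zero $K_0$-subrepresentations of $\mathfrak a$, so their tensor product is non-trivial. By (W2), every element of $U\pi$ occurs in the support of some $y_{2j}$, and hence in $\pi U'$. ∎

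**Lemma 6.4.** *Let $U\ne W$ be walls. Suppose $\operatorname{Hom}(\mathfrak a\mathfrak c,\mathfrak c'\mathfrak b)\neq0$, where $\mathfrak c,\mathfrak c'\in W$, $\mathfrak c$ is big, and $\mathfrak a,\mathfrak b\in U$ are not both characters. Then $U\perp W$.*

*Proof.* Let $\mathfrak g\in W$ be the constituent of $M_n$ containing $\mathfrak{so}_n$, respectively the non-trivial constituent of $\mathbb C^N$. Lemma 6.3 gives $U\mathfrak c=\mathfrak cU$. Since $\mathfrak g$ occurs in a power of $\mathfrak c$, a second application gives $U\mathfrak g=\mathfrak gU$.

The representation $\mathfrak g\bar{\mathfrak g}$ contains no non-trivial character, and so no non-trivial element of $U$. Tensoring with $\mathfrak g$ on either side is therefore fully faithful on the representations of $U$, and the two images agree. Put $A=A_U$. We obtain a Q-system $A'$ in $U$ and a unitary intertwiner
$$y\colon A\otimes\mathfrak g\to\mathfrak g\otimes A'$$
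compatible with units and multiplications.

**Orthogonal setting.** For $X\in i\mathfrak{so}_n$ consider
$$Y_1=y(X\otimes1)y^*,\quad Y_2=y(1\otimes X)y^*,\quad Y_3=X\otimes1,\quad Y_4=1\otimes X.$$
Then $Y_1+Y_2=Y_3+Y_4$. Tracelessness gives $Y_1\perp Y_2$ and $Y_3\perp Y_4$. Under conjugation by $\mathfrak gA'$, the operator $Y_1$ lies in a copy of $A\bar A$, while $Y_3$ lies in a copy of $\mathfrak g\bar{\mathfrak g}\ominus1$. These are disjoint, so $Y_1\perp Y_3$. The mirror argument gives $Y_2\perp Y_4$. Hence
$$\|Y_2-Y_3\|^2=\langle Y_2-Y_3,Y_4-Y_1\rangle=0 .$$

So $y$ commutes with $SO_n$ acting on $\mathfrak g$ alone. This action is multiplicity free. On each irreducible summand, $y$ is thus the flip composed with an equivariant algebra isomorphism $A\to A'$. By (W4) these isomorphisms coincide.

Consequently there is a map $\theta\colon U\to U$ with $ac=c\,\theta(a)$ for all $a\in U$ and all coefficients $c$ of $\mathfrak g$. From $1\subseteq\mathfrak g\mathfrak g$ we get $\theta^2=\mathrm{id}$, and from $\mathfrak g\subseteq\mathfrak g\mathfrak g$ we get $\theta^2=\theta$. So $\theta=\mathrm{id}$.

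**Symmetric setting.** The representation $A'\ominus1$ is irreducible of dimension $N-1$, and a transposition has trace $N-3$ on it. So it is isomorphic to $A\ominus1$, and by (W3) we may take $A'=A$. Then $y$ is given by a magic unitary $(p_{ij})$ acting on $\mathbf 1^\perp$, with $gp_{ij}g^{-1}=p_{gi,gj}$ for $g\in S_N$.

Suppose $p_{12}\ne0$. Counting ranks in a row shows that it has rank one. Its range is invariant under $S_{N-2}$, so it is spanned by the projection to $\mathbf 1^\perp$ of a vector $ae_1+be_2$. Orthogonality in rows and columns gives $N|a|^2=N|b|^2=|a+b|^2$, which is impossible for $N\ge5$. So $y$ is the flip.

In both settings $U$ commutes with the coefficients of $\mathfrak g$, and these generate $W$. ∎

## 7. Step 4: Reduced Words

**Definition 7.1.** A wall $U$ *passes* a syllable $\alpha$ if $U\perp\mathsf L(\alpha)$. It then arrives at $U^\alpha$.

For a word $w=\alpha_1\cdots\alpha_m$ of syllables, let $\mathsf W(w)$ be the set of walls which, for some $j$, successively pass $\alpha_1,\dots,\alpha_{j-1}$ and arrive at $\mathsf L(\alpha_j)$. The word is *reduced* if $\mathsf R(\alpha_i)\notin\mathsf W(\alpha_{i+1}\cdots\alpha_m)$ for all $i$.

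By Lemma 3.3, $w$ is reduced if and only if $\bar w$ is.

**Proposition 7.2.** *Every constituent $\sigma$ of a non-empty reduced word $w=\alpha_1\alpha_2\cdots$ satisfies*
$$\mathsf L(\alpha_1)\in\mathsf D(\sigma)\subseteq\mathsf W(w).$$
*In particular, $\sigma$ is not a character.*

*Proof.* This is clear for one syllable. Assume it up to length $m$. For length $m+1$, the first assertion follows from Lemma 6.2(a).

For the second, write $w=v\beta$ with $v=\alpha_1\cdots\alpha_m$, and put $U'=\mathsf L(\beta)$. Let $U\in\mathsf D(\sigma)\setminus\mathsf W(v)$. We must show that $U$ passes $v$ and arrives at $U'$.

By Frobenius reciprocity,
$$\operatorname{Hom}(\mathfrak cv,v\mathfrak b)\ne0\tag{7.1}$$
for a big $\mathfrak c\in U$ and some $\mathfrak b\subseteq\beta\bar\beta$. By induction and Lemma 6.3, $\mathfrak b$ is big and $U\pi=\pi U'$ for a constituent $\pi$ of $v$. It follows that
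$$U\pi\bar\pi=\pi\bar\pi U.\tag{7.2}$$

**Part 1: It suffices to show $U\perp\mathsf L(\alpha_1)$ or $U'\perp\mathsf R(\alpha_m)$.** By mirror symmetry assume the former. Write $v=\alpha_1v'$ and $\mathfrak c\alpha_1\cong\alpha_1\mathfrak c'$ with $\mathfrak c'\in U^{\alpha_1}$. Then (7.1) gives $\operatorname{Hom}(\mathfrak d\mathfrak c'v',v'\mathfrak b)\ne0$ for some $\mathfrak d\in\mathsf R(\alpha_1)$.

The words $\mathfrak c'v'$ and $v'\mathfrak b$ are reduced of length $m$, and $\mathsf R(\alpha_1)$ lies in neither $\mathsf W(\mathfrak c'v')$ nor $\mathsf W(v'\mathfrak b)$. So $\mathfrak d$ is a character, by induction and Lemma 6.2(b). It commutes with $U^{\alpha_1}$. Hence some constituent $\sigma'$ of $v'\mathfrak b$ has $U^{\alpha_1}\in\mathsf D(\sigma')$. By induction $U^{\alpha_1}\in\mathsf W(v'\mathfrak b)$. As $U^{\alpha_1}\notin\mathsf W(v')$, this wall passes $v'$ and arrives at $U'$.

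From now on suppose that neither commutation holds. Put $W_1=\mathsf L(\alpha_1)$, and note that $W_1\neq U$.

**Part 2: $U$ is infinite-dimensional.** Choose a big $\mathfrak g\in W_1$ contained in $\pi\bar\pi$. Let $\mathfrak a\in U$ be big, and let $\tau$ be a constituent of $\mathfrak a\mathfrak g$. Then $d_\tau\ge d_{\mathfrak a}$ by Lemma 6.2(a).

We have $U\notin\mathsf D(\bar\tau)$. Otherwise $\operatorname{Hom}(\bar{\mathfrak a}\mathfrak a\mathfrak g,\mathfrak g\mathfrak b')\ne0$ for a big $\mathfrak b'\in U$, and Lemma 6.4 would give $U\perp W_1$. By the mirror version of Lemma 6.2(a), every element of $\tau U$ therefore has dimension at least $d_\tau$.

By (7.2), one of these elements lies in $\pi\bar\pi$. So $d_{\mathfrak a}\le d_\pi^2$ for all $\mathfrak a\in U$. But the dimensions in $U$ are unbounded.

**Part 3: $U\cong\mathcal O(S_N)$.** We are in the symmetric setting. After moving characters to the right and conjugating $U'$, we may assume $\alpha_i\in W_i$ for walls $W_i$. Transport is then trivial. For $m=1$, equation (7.2) and Lemma 6.4 give $U\perp W_1$. So let $m\ge2$.

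Now let $\mathfrak c\in U$ be an arbitrary big representation, and let $\sigma'$ be a constituent of $\mathfrak c\pi$. Then $\sigma'\subseteq\pi\mathfrak b$ for some big $\mathfrak b\in U'$, and so $W_1\in\mathsf D(\sigma')$. Choose constituents
$$\pi_1\subseteq\alpha_2\cdots\alpha_m\mathfrak b,\qquad\pi_2\subseteq\mathfrak c\,\alpha_1\cdots\alpha_{m-1}$$
with $\sigma'\subseteq\alpha_1\pi_1$ and $\sigma'\subseteq\pi_2\alpha_m$. By induction, $W_1\notin\mathsf D(\pi_1)\cup\mathsf D(\pi_2)$ and $W_m\notin\mathsf D(\bar\pi_2)$.

Since $W_1\in\mathsf D(\sigma')$, Lemma 6.3 gives $W_1\pi_2=\pi_2W_m$. Thus $\sigma'\in W_1\pi_1\cap W_1\pi_2$. By Lemma 6.2(b), $\pi_2\cong\gamma\pi_1$ for a character $\gamma\in W_1$. Therefore
$$\gamma^{-1}U\gamma\in\mathsf D(\pi_1)\subseteq\mathsf W(\alpha_2\cdots\alpha_m\mathfrak b).$$

This wall cannot reach $\mathfrak b$, because $U'$ does not commute with $W_m$. So it reaches $\alpha_j$, where $j\ge2$ is the first index with $W_j=\gamma^{-1}U\gamma$, and $\alpha_j$ can be commuted to the front. Hence $\pi_1$ lies both in $\alpha_j\pi_3$ and in $(\gamma^{-1}\mathfrak c\gamma)\pi_4$, for irreducibles with $W_j\notin\mathsf D(\pi_3)\cup\mathsf D(\pi_4)$. By Lemma 6.2(b), $\bar\alpha_j\gamma^{-1}\mathfrak c\gamma$ contains a character. So $d_{\mathfrak c}=d_{\alpha_j}$.

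The index $j$ depends only on $\gamma$, which has at most two values. But $S_N$ has big representations of the three distinct dimensions $N-1$, $N(N-3)/2$ and $(N-1)(N-2)/2$. This contradiction completes the induction. ∎

## 8. Step 5: Synthesis

### 8.1. Strings of Letters

A *string* is a word $s=u_1\cdots u_m$ of letters with $\mathsf R(u_i)=\mathsf L(u_{i+1})$ for all $i<m$.

**Lemma 8.1.** *Every constituent of a string $s$ is a character or a syllable with walls $\mathsf L(u_1)$ and $\mathsf R(u_m)$. For every character $\gamma$, the space $\operatorname{Hom}(\gamma,s)$ is spanned by elementary tensors. If $\mathsf L(u_1)$ is free, no determinants are needed.*

*Proof.* By induction, $s\bar s$ has coefficients in $\mathsf L(u_1)$ and $\bar ss$ has coefficients in $\mathsf R(u_m)$. The descriptions below and (W2) then give the first claim.

In the symmetric setting, $s=u_0^{\otimes m}\gamma'$ for a character $\gamma'$. The fixed vectors of $u_0^{\otimes m}$ are spanned by partitions. For $K=S_N$, the vectors transforming by the sign are spanned by the antisymmetrized basis vectors, and the non-zero ones among these are determinants.

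Consider a free wall in the orthogonal setting. By (W3) and (W4), $\bar u_i$ and $u_{i+1}$ induce the same action on $M_n$. So $u_{i+1}=\bar u_i\gamma_i$ for characters $\gamma_i$. Thus $s$ is an alternating word times a character, and non-crossing pairings suffice.

For a commutative wall $\mathcal O(K)$, Lemma 3.3 shows that conjugation by $s$ is a tensor product of $m$ actions of $K$ on $M_n$. Each extends the standard action of $PO_n$, so it is conjugation by $g$ or by $\bar g$. Hence $s$ has the same endomorphisms as a tensor product of standard and conjugate representations of $O_n$ or $U_n$. By the first fundamental theorem [We39], the semi-invariants of each weight are spanned by products of pairs and determinants. ∎

**Lemma 8.2.** *Let $v,u$ be letters with $\mathsf R(v)\perp\mathsf L(u)$. After enlarging $\mathcal A$, there are letters $u',v'$ with $v_{ij}u_{kl}=u'_{kl}v'_{ij}$ and*
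$$\mathsf L(u')^v=\mathsf L(u),\quad \mathsf R(u')^{v'}=\mathsf R(u),\quad \mathsf L(v')=\mathsf L(v)^{u'},\quad \mathsf R(v')=\mathsf R(v)^u .$$

*Proof.* In the symmetric setting, write $v=v_0\gamma$ and $u=u_0\gamma'$. Take $u'=\gamma u_0\gamma^{-1}$ and $v'=v_0\gamma\gamma'$.

In the orthogonal setting let $\theta$ be the transport of $\mathsf L(u)$ along $\bar v$. Let $u'$ be the fundamental matrix of $U_n^+$, and divide $\mathcal A*\mathcal O(U_n^+)$ by the relations
$$u'_{kl}u'^*_{pq}=\theta(u_{kl}u_{pq}^*).$$
They equate two unitary representations. So the quotient is again of Kac type, and restriction extends to it.

The algebra $\mathcal A$ embeds into this quotient. Indeed, place $\mathcal A$ in a $\mathrm{II}_1$ factor $\mathcal M$. Any two unital embeddings of $M_n$ into $M_n\otimes\mathcal M$ are unitarily conjugate, so the relations have a unitary solution $u'$ over $\mathcal M$. They also make $\bar u'$ an isometry, and hence a unitary.

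Now put $v'_{ij}=n^{-1}\sum_{k,l}u'^*_{kl}v_{ij}u_{kl}$. The relations give $u'_{kl}v'_{ij}=v_{ij}u_{kl}$, that is, $v'_{23}=u'^*_{13}v_{23}u_{13}$ in leg notation. This shows that $v'$ is a unitary representation and a letter. Conjugating scalar matrices by the two sides gives the identities between walls. ∎

### 8.2. Proof of the Main Theorem

**Theorem 8.3.** *Under the hypotheses of the Main Theorem, every space $\operatorname{Fix}(w)$ is spanned by the elementary tensors it contains.*

*Proof.* We first express $u$ through letters.

**Case $\mathcal O$:** $u$ is a letter, with $n=N$.

**Case $\mathcal B$:** $u$ is the sum of a character on $\mathbb C\mathbf 1$ and a letter on $\mathbf 1^\perp$, with $n=N-1$. Each word splits accordingly.

**Case $\mathcal S$:** The singletons make all row and column sums of $u$ equal to one character $\gamma$. The four-block gives $u_{ij}u_{ik}^*=0$ for $j\ne k$. So $u\gamma^{-1}=(u_{ij}u_{ij}^*)$ is a magic unitary, and it generates $\mathcal O(PG)$. This is a wall by Proposition 5.1 or by hypothesis. Hence $u$ is a letter.

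It now suffices to show that $\operatorname{Hom}(\gamma,w)$ is spanned by elementary tensors for every word $w$ of letters and every character $\gamma$. We use induction on the length of $w$, for all $\mathcal A$ at once.

Enlarging $\mathcal A$ does not change intertwiners, and the exchanges of Lemma 8.2 only permute legs. So we may assume $w=s_1\cdots s_r$ with strings $s_i$, where $r$ is minimal under such exchanges.

Choose a syllable $\alpha_i\subseteq s_i$ for each $i$. We claim that $\alpha_1\cdots\alpha_r$ is reduced. Otherwise some $\mathsf R(s_i)$ passes $s_{i+1},\dots,s_{j-1}$ and arrives at $\mathsf L(s_j)$. Move the letters of $s_j$, one at a time, to the end of $s_i$. By the identities of Lemma 8.2, the intermediate strings remain strings and the moved letters extend $s_i$. This lowers $r$, a contradiction.

Let $P_i$ project $s_i$ onto the sum of its one-dimensional subrepresentations. By Proposition 7.2, $\bigotimes_i(1-P_i)$ kills $\operatorname{Hom}(\gamma,w)$. So this space is spanned by vectors obtained by inserting some $t\in\operatorname{Hom}(\gamma',s_i)$, with $\gamma'$ a character, into some
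$$x\in\operatorname{Hom}(\gamma,\,s_1\cdots s_{i-1}\,\gamma'\,s_{i+1}\cdots s_r).$$
By Lemma 8.1 we may take $t$ elementary. If $r=1$, then $x$ is a scalar. Otherwise we absorb $\gamma'$ into a neighboring letter and take $x$ elementary by induction. The resulting vector is elementary. ∎

**Corollary 8.4.** *The Corollary stated in the introduction holds.*

*Proof.* A fixed elementary tensor is invariant under a reflection in $H$, so it has an even number of determinants. Each uses $N$ legs in case $\mathcal O$ and at least $N-1$ legs in case $\mathcal S$. This proves (a). Relations with fewer than $b$ legs are thus equivalent to partition relations, and these generate an easy category.

If $\mathsf L(u)$ is commutative, then $s_{13}\in\operatorname{End}(u\bar uu)$, and so $0\in X(\mathcal C_G)$. Hence $0\notin X(\mathcal C_G)$ forces the walls of all strings in the preceding proof to be free. Then no determinants occur. In both situations $G$ is easy, and $Z(\mathcal C_G)\in\mathsf Q$ by [MW20]. ∎

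### 8.3. Sharpness

**The bound $2N$.** The group $\{g\in U_N:\det(g)^2=1\}$ is of case $\mathcal O$. It fixes a product of two determinants in $u^{\otimes2N}$. It fixes no partition vector there, because it contains $SU_N$.

**The bound $2N-2$.** Let $\Gamma\subset S_N\times S_N$ consist of the pairs of equal sign, and let $v,v'$ be its two permutation representations. In $\mathcal O(\Gamma)\rtimes\mathbb Z_2$, with generator $t$ exchanging them, put $u=vt$. This defines a quantum group of case $\mathcal S$ with $u^{\otimes(2N-2)}=(vv')^{N-1}$.

The product of a determinant on the $v$-legs and one on the $v'$-legs is fixed. A fixed partition has no block with legs of both kinds. It is therefore invariant under $S_N\times S_N$, and so orthogonal to that product.

**The exception $n=4$.** Let $a,b$ be the fundamental representations of $\mathcal F=\mathcal O(SU_2)*\mathcal O(SU_2)$. Over $\mathcal F\otimes\mathcal F$ put $v=a_1a_2$ and $v'=b_2b_1$, where the indices name the tensor factor. Take the semidirect product with the group $\mathbb Z_2$ exchanging the factors, which acts in $v$ and $v'$ by the flip of $\mathbb C^2\otimes\mathbb C^2$. Then adjoin, by a crossed product, a character $t$ with $t^2=1$ and $tvt=v'$. In a suitable basis, $u=vt$ generates a quantum group containing $O_4$.

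The word $(\bar uuu\bar u)^2=(v'v'vv)^2$ contains $\Pi=(\Lambda^2v'\,\Lambda^2v)^2$. This has a non-zero fixed vector, because $\operatorname{ad}b_2$ commutes with $\operatorname{ad}a_1$.

A fixed elementary tensor is invariant under $SO_4\times SO_4$. So it is the product of an elementary tensor on the $v$-legs and one on the $v'$-legs. If it is not orthogonal to $\Pi$, then each factor pairs both halves of $\Lambda^2\mathbb C^4$ non-trivially. The tensor then has a non-zero component in $(\operatorname{ad}b_2\operatorname{ad}a_2)^2$, which has no fixed vector by freeness.

Hence the theorem fails in case $\mathcal O$ for $N=4$. Passing to $1\oplus u$ shows that it fails in case $\mathcal B$ for $N=5$.
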